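\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}

\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\boom}{\hfill$\square$\par\medskip}
\newcommand{\LA}{${\cal LA}$}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\cal A}}
\newcommand{\E}{{\cal E}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\I}{{\cal I}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\gpd}{\rightrightarrows}
\newcommand{\Exp}{\operatorname{Exp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{{\bf INTEGRATION OF DOUBLE LIE ALGEBROIDS AND OF THE DOUBLE OF A
LIE BIALGEBROID}}
\author{Claude}
\date{Autonomous unpublished manuscript}
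\maketitle

In this paper we determine which double Lie algebroids come from double Lie
groupoids. Mackenzie \cite{M98} introduced the abstract notion and showed
that every double Lie groupoid gives an instance of it. His main theorem says
that Lie algebroid structures on $A$ and $A^*$ form a Lie bialgebroid exactly
when $T^*A$ is a double Lie algebroid, and he also identified the vacant
double Lie algebroids with matched pairs. We obtain global forms of these
results.

Firstly, a double Lie algebroid has to be integrated twice. The first step,
to an \LA-groupoid, was settled by Bursztyn, Cabrera and del Hoyo
\cite{BCH16}. The second has been carried out only under various sufficient
conditions, and the general case is recorded as open in \cite{An}. To an
\LA-groupoid whose Lie algebroid is integrable we attach monodromy groups,
which lie in its core. We prove that it integrates to a double Lie groupoid
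if and only if these groups are uniformly discrete, and that there is then a
universal integration (Theorems \ref{thm:LA} and \ref{thm:DLA}).

Secondly, we prove that $(A,A^*)$ comes from a symplectic double groupoid if
and only if $T^*A$ comes from a double Lie groupoid, so that the same
criterion decides this question (Theorem \ref{thm:Manin}). For matched pairs,
and for Lie bialgebroids whose anchors together span $TM$, the criterion
reduces to the integrability of the two side Lie algebroids
(Theorem \ref{thm:Z0}).

Thirdly, we show that the new obstruction does occur. Weinstein \cite{W88}
proposed that Poisson groupoids be integrated to symplectic double groupoids,
and Stefanini \cite{St07} asked whether this is possible whenever the Poisson
manifolds involved are integrable. It is not: there is a counterexample of
dimension five. There is also a double Lie algebroid over a point which is
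not integrable (Theorem \ref{thm:no}).

The first two sections construct the universal double groupoid as an
algebraic object and study smooth families in it.

\section{THE SQUARES OF AN \LA-GROUPOID}

Source 1-connected groupoids are often not Hausdorff, and here they serve in
turn as bases. We therefore assume the Hausdorff and countability axioms only
for the double base $M$ and for vector bundles over it. We use three facts
from \cite{MM}; for the second see also \cite{MX}.
\begin{itemize}
\item[(L1)] An integrable Lie algebroid $E$ has a source 1-connected
integration $\G(E)$.
\item[(L2)] For such an $E$, every morphism from $E$ to the Lie algebroid of
a Lie groupoid $G$ integrates to a unique morphism $\G(E)\to G$.
\item[(L3)] A Lie algebroid which has a fibrewise injective morphism to an
integrable one is integrable.
\end{itemize}
For (L3), embed $E\to P$ as a subalgebroid of the product of $TP$ with the
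target. The proofs in \cite{MM} rest on monodromy groupoids of foliations and
on covering spaces of leaves, and apply equally over a non-Hausdorff base. We
need that extension only when the groupoid $H$ below is not Hausdorff.

An element $x$ of a double groupoid $(S;H,V;M)$ is a square with top and
bottom edges $\top x,\bot x\in H$ and left and right edges $\ell x,rx\in V$.
The horizontal product $x\circ y$ is defined when $rx=\ell y$, and has
identities $1_v$, $v\in V$. The vertical product $x\bullet y$ is defined when
$\bot x=\top y$, and has identities $1_h$, $h\in H$. The sources are $r$ and
$\bot$. In a {\em double Lie groupoid} all four structures are Lie groupoids
and $(\bot,r)\colon S\to H\times_MV$ is a submersion. As in \cite{St07}, we
omit the requirement of \cite{M92} that this map be surjective, since it
fails for the double groupoids of Lu and Weinstein \cite{LW}.

An {\em \LA-groupoid} $(\Om;H,B;M)$ consists of Lie algebroids $\Om\to H$ and
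$B\to M$ and a Lie groupoid $\Om\gpd B$, whose structure maps are Lie
algebroid morphisms over those of a Lie groupoid $H\gpd M$, and whose source
is fibrewise surjective \cite{M92}. We write $\tilde\ell$, $\tilde r$,
$w\cdot w'$ for its target, source and product, $\tilde a$ for its anchor,
and $A$ for the Lie algebroid of $H$. The {\em core} is
$C=\ker\tilde r|_M$. The maps $\tilde a$ and $\tilde\ell$ restrict to
$\partial_A\colon C\to A$ and $\partial_B\colon C\to B$, and we put
$$
Z=\ker\partial_A\cap\ker\partial_B .
$$
This is a family of subspaces $Z_m\subseteq C_m$, in general of varying
dimension.

The Lie algebroid of $S\gpd H$ is an \LA-groupoid, which $S$ is said to
{\em integrate}. The Lie algebroid of $\Om\gpd B$ is a double Lie algebroid
$(\A;A,B;M)$ with core $C$, and $\partial_A$, $\partial_B$ are the core maps
of its two anchors \cite{M98,M00}.

For the rest of this section and the next, suppose that the Lie algebroid
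$\Om\to H$ is integrable. By (L3) so are $B$ and the Lie algebroid
$\Om_2=\Om\times_B\Om$ of composable pairs. Put
$$
\Ga=\G(\Om),\qquad \Ga_2=\G(\Om_2),\qquad V=\G(B).
$$
We write $\top$, $\bot$, $\bullet$ for the target, source and product of
$\Ga\gpd H$. By (L2) the target, source, identity and inversion of $\Om$
integrate to morphisms
$$
\ell,r\colon\Ga\to V,\qquad \eps\colon V\to\Ga,\qquad \iota\colon\Ga\to\Ga .
$$
The two projections and the product $\Om_2\to\Om$ integrate to
$p_1,p_2,\mu\colon\Ga_2\to\Ga$. Thus the elements of $\Ga$ are squares.
However $\mu$ need not define a horizontal product on $\Ga$, because $\Ga_2$
is not the fibre product $\Ga\times_V\Ga$ in general \cite{St07,Al20}. The
following is what remains true.

\begin{lem}\label{lem:Ga}
{\em (i)} Any two adjacent edges define a submersion from $\Ga$ to the
corresponding fibre product of $H$ and $V$ over $M$.

{\em (ii)} The maps $(p_1,p_2)$, $(p_1,\mu)$ and $(\mu,p_2)$ are local
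diffeomorphisms from $\Ga_2$ to $\Ga\times_{r,\ell}\Ga$,
$\Ga\times_{\ell,\ell}\Ga$ and $\Ga\times_{r,r}\Ga$ respectively.

{\em (iii)} There are three smooth maps $\Ga\to\Ga_2$ whose composites with
$(p_1,p_2,\mu)$ send $\gamma$ to
$$
(\gamma,\eps r\gamma,\gamma),\qquad (\eps\ell\gamma,\gamma,\gamma),\qquad
(\gamma,\iota\gamma,\eps\ell\gamma).
$$
\end{lem}

\pf Along a fibre of $\bot$, the derivative of $r$ is a right translate of
$\tilde r$. So $r$ maps this fibre submersively to a source fibre of $V$, and
$(\bot,r)$ is a submersion. The other corners follow on applying $\iota$ and
the inversion of $\Ga$.

By (i), the three fibre products in (ii) are Lie groupoids. Each of the three
maps is a morphism which induces an isomorphism of Lie algebroids, and is
therefore a local diffeomorphism.

For (iii), integrate the morphisms $\Om\to\Om_2$ which send $w$ to
$(w,1_{\tilde rw})$, $(1_{\tilde\ell w},w)$ and $(w,w^{-1})$.
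\boom

If $w\in\Om$ has zero anchor, we write $\exp w$ for its exponential in the
isotropy group of $\Ga$. The estimate in the next proof is a crude form of
Yorke's bound for periods \cite{Y}.

\begin{lem}\label{lem:Exp}
For each $m\in M$ there is a diffeomorphism $\Exp$, from a neighbourhood of
$0_m$ in $\Om$ to a neighbourhood of $1_m$ in $\Ga$, with the following
properties. It carries $\Om_h$ into $\bot^{-1}(h)$. It agrees with $\exp$ on
elements with zero anchor. If $\Exp w$ has the same four edges as $1_h$, then
$w=k\cdot0_h$ with $k\in Z$.
\end{lem}

\pf Take a frame $e_i$ of $\Om$ near $1_m\in H$. For small
$w=\sum c_ie_i(h)$, let $\Exp w$ be the value at time $1$ of the integral
curve through $1_h$ of the right invariant field $\sum c_i\vec e_i$, taken
within a fixed coordinate neighbourhood. This is a diffeomorphism near $0_m$
and has the first two properties.

The map $(\ell,\top,r)\colon\Ga\to V\times_MH\times_MV$ relates $\vec e_i$ to
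the field
$$
X_i(v,h,v')=\bigl(\tilde\ell(e_i(h))\,v,\ \tilde a(e_i(h)),\
\tilde r(e_i(h))\,v'\bigr).
$$
So the integral curve projects to an integral curve $z$ of $\sum c_iX_i$.
After shrinking the domain of $\Exp$, the curve $z$ stays in a coordinate
ball on which this field has Lipschitz constant at most $\frac12$. If
$\Exp w$ has the edges of $1_h$, then $z(1)=z(0)$, and so
$\dot z(\sigma)=\int_0^1(\dot z(\sigma)-\dot z(\tau))\,d\tau$. Hence
$\max|\dot z|\leq\frac12\max|\dot z|$, and $\dot z=0$. Thus $\tilde\ell w$,
$\tilde aw$ and $\tilde rw$ all vanish. Since $\tilde a$ is a groupoid
morphism, $k=w\cdot0_{h^{-1}}$ lies in $Z$.
\boom

\section{THE UNIVERSAL DOUBLE GROUPOID}

Let $S$ be any double groupoid, and let morphisms of $H$ and $V$ to its sides
be given. Call $\chi\colon\Ga\to S$ {\em multiplicative} if it respects the
four edges and
\begin{equation}\label{eq:mult}
\chi(\gamma\bullet\gamma')=\chi(\gamma)\bullet\chi(\gamma'),\qquad
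\chi(\mu\xi)=\chi(p_1\xi)\circ\chi(p_2\xi)
\end{equation}
for all composable $\gamma,\gamma'\in\Ga$ and all $\xi\in\Ga_2$. Such a map
preserves vertical identities and inverses. By \ref{lem:Ga}(iii),
$\chi(\eps v)$ is a horizontal identity and $\chi(\iota\gamma)$ is the
horizontal inverse of $\chi(\gamma)$.

Double groupoids with the fixed sides $H$ and $V$ are many-sorted algebras
defined by equations, with one sort for each possible quadruple of edges. They
may therefore be given by generators and relations.

\begin{df}
The {\em universal double groupoid} $\Pi=\Pi(\Om)$ is the double groupoid
with sides $H$ and $V$ which has one generator $q(\gamma)$ for each
$\gamma\in\Ga$, with the same edges as $\gamma$, and whose relations say that
$q$ is multiplicative.
\end{df}

Every multiplicative map factors uniquely through $q$; to see this for a
target with other sides, pull the target back to $H$ and $V$. Every element
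of $\Pi$ is a {\em word} in the generators, meaning an iterated product using
$\circ$ and $\bullet$.

If $w,w'\in\Om$ are composable and have zero anchors, then (\ref{eq:mult})
for $\xi=\exp(w,w')$ gives
\begin{equation}\label{eq:exp}
q(\exp(w\cdot w'))=q(\exp w)\circ q(\exp w').
\end{equation}
For $k,k'\in Z_m$ we have $k\cdot k'=k+k'$, so the sets in the next
definition are additive groups.

\begin{df}
The {\em monodromy group} of $\Om$ at $m\in M$ is
$$
N_m=\{k\in Z_m\mid q(\exp k)=1_m\}.
$$
The monodromy $N=\bigcup N_m$ is {\em uniformly discrete} if some
neighbourhood of the zero section in $C$ contains no nonzero element of $N$.
\end{df}

To study the smoothness of $\Pi$ we borrow a term from diffeology. A map $f$
from a manifold to $\Pi$ is a {\em plot} if, near each point, it is given by
a fixed word in maps $q\circ g_1,\dots,q\circ g_j$, where the $g_i$ are
smooth maps to $\Ga$. Plots have smooth edges. They are closed under both
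products, both inversions, and precomposition with smooth maps, and they
include smooth families of identities.

We treat differential forms at the same time. Fix a 2-form $\omega$ on $\Ga$
which is multiplicative for $\bullet$ and satisfies
\begin{equation}\label{eq:omega}
\mu^*\omega=p_1^*\omega+p_2^*\omega .
\end{equation}
Until \S\ref{sect:bi} one may take $\omega=0$. The following proposition is
the main step of the paper.

\begin{prop}\label{prop:plots}
{\em (i)} If $f$ is a plot and $f(u)=q(\gamma)$, then near $u$ we have
$f=q\circ g$, where $g$ is smooth and $g(u)=\gamma$.

{\em (ii)} Let $s\in\Pi$. Any two germs of smooth maps to $H$ and $V$, which
pass through two adjacent edges of $s$ and agree at the common corner, are
the corresponding edges of a germ of a plot through $s$.

{\em (iii)} If $q$ is injective near $\eps v$ for each $v\in V$, then the
form $\sum g_i^*\omega$ depends only on the plot $f$, and not on the word
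which represents it.
\end{prop}

Instead of following chains of relations, we construct a double groupoid
whose elements are sets of germs, and map $\Pi$ into it.

Fix $n$, and let {\em germ} mean germ at $0\in\R^n$. Let ${\cal P}$ be the
set of pairs $(f,\theta)$, where $f$ is a germ of a map to $\Pi$ with smooth
edges and $\theta$ is a germ of a 2-form on $\R^n$. Compose the first
components pointwise and add the second components, for both products. Then
${\cal P}$ is a double groupoid, whose sides consist of the smooth germs in
$H$ and in $V$. For a smooth germ $g$ in $\Ga$ put
$[g]=(q\circ g,g^*\omega)$. The map $g\mapsto[g]$ satisfies (\ref{eq:mult})
for germs, and so preserves identities and inverses in the sense explained
above. Define
$$
\E_\gamma=\{[g]\mid g(0)=\gamma\},\qquad \I_v=\E_{\eps v},\qquad
\I_h=\E_{1_h}.
$$
A product of subsets of ${\cal P}$ will mean the set of all those products of
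their elements which are defined.

\begin{df}\label{df:coset}
A {\em coset} with top, bottom, left and right edges $h,h',v,v'$ is a subset
$\E\subseteq{\cal P}$, the edges of whose elements take these values at $0$,
such that the following hold.

{\em (a)} Any two smooth germs through adjacent members of $h,h',v,v'$, which
agree at the common corner, are the corresponding edges of an element of
$\E$.

{\em (b)} For $x\in\E$, the elements of $\E$ with the same left, right, top
or bottom edge as $x$ form, respectively, the sets
$$
x\circ\I_{v'},\qquad \I_v\circ x,\qquad x\bullet\I_{h'},\qquad
\I_h\bullet x .
$$
\end{df}

\begin{lem}\label{lem:E}
Each $\E_\gamma$ is a coset, and
$$
\E_\gamma\bullet\E_{\gamma'}=\E_{\gamma\bullet\gamma'},\qquad
\E_{p_1\xi}\circ\E_{p_2\xi}=\E_{\mu\xi}.
$$
The vertical and horizontal inversions carry $\E_\gamma$ to
$\E_{\gamma^{-1}}$ and to $\E_{\iota\gamma}$.
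\end{lem}

\pf The first equation holds because the product of $\Ga$ is a submersion.
The second holds because $(p_1,p_2)$ is a local diffeomorphism and $\mu$ is a
submersion, by \ref{lem:Ga}. The statement about inversions was noted above.

Property (a) is \ref{lem:Ga}(i). By the two equations and \ref{lem:Ga}(iii),
the four sets in (b) lie in $\E_\gamma$. Conversely, let $g,g'$ be germs
through $\gamma$. If they have the same top edge, then
$[g']=[g]\bullet[g^{-1}\bullet g']$. If they have the same left edge, lift
$(g,g')$ under $(p_1,\mu)$ to a germ $\xi$ in $\Ga_2$ through the first point
provided by \ref{lem:Ga}(iii). Then $[g']=[g]\circ[p_2\xi]$, with
$p_2\xi(0)=\eps r\gamma$. The two remaining cases are the same.
\boom

In particular the sets $\I_h$ and $\I_v$ are cosets, and they multiply and
invert in the same way as the squares $1_h$ and $1_v$. This is all that the
next proof uses about them, so we may appeal to the symmetries of the square.

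\begin{lem}\label{lem:T}
The cosets form a double groupoid with sides $H$ and $V$, whose identities
are the sets $\I_v$ and $\I_h$.
\end{lem}

\pf Let $\E$ and $\F$ be cosets, with $v$ the right edge of $\E$ and the left
edge of $\F$. Let $h_1$ and $h_2$ be their bottom edges. We first show that
$\E\circ\F$ is a coset. All inverses of squares in this proof are horizontal.

For (a), let a top germ and a left germ be given. The product of $H$ is a
submersion, so the top germ factors into germs through the top edges of $\E$
and $\F$. Choose $x\in\E$ with the given left edge and the first factor as
top edge. Then choose $y\in\F$ with left edge $rx$ and the second factor as
top edge. The element $x\circ y$ is as required.

For (b), let $x,x'\in\E$ and $y,y'\in\F$, with $x\circ y$ and $x'\circ y'$
defined. Suppose these products have the same left edge. Then $x'=x\circ i$
with $i\in\I_v$. The element $i\circ y'$ of $\F$ has the same left edge as
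$y$, so it equals $y\circ j$ with $j$ in the appropriate set $\I_{v'}$. Hence
$x'\circ y'=(x\circ y)\circ j$. Conversely, every such product lies in
$\E\circ\F$, since $y\circ j\in\F$.

Suppose instead that the two products have the same top edge. By (a) for
$\I_v$ there is an $i\in\I_v$ with left edge $rx'$ and top edge
$(\top x')^{-1}(\top x)$. Replacing $x',y'$ by $x'\circ i$ and
$i^{-1}\circ y'$, we may assume that $\top x'=\top x$ and $\top y'=\top y$.
Then $x'=x\bullet j_1$ and $y'=y\bullet j_2$, with $j_1\in\I_{h_1}$ and
$j_2\in\I_{h_2}$. Comparing the middle edges gives $rj_1=\ell j_2$, and so
\begin{equation}\label{eq:inter}
(x\bullet j_1)\circ(y\bullet j_2)=(x\circ y)\bullet(j_1\circ j_2),
\qquad j_1\circ j_2\in\I_{h_1h_2}.
\end{equation}
Conversely, let $j\in\I_{h_1h_2}$ have top edge $\bot(x\circ y)$. Choose
$j_1\in\I_{h_1}$ with top edge $\bot x$ and left edge $\ell j$, and put
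$j_2=j_1^{-1}\circ j\in\I_{h_2}$. Then (\ref{eq:inter}) shows that
$(x\circ y)\bullet j\in\E\circ\F$. So $\E\circ\F$ is a coset.

Next observe that two cosets with the same edges coincide, provided that
every germ through their left edge is the left edge of a common element. This
is immediate from (b). By (a), it applies in particular when one coset
contains the other.

The product $\circ$ of cosets is associative, and (b) shows that the $\I_v$
are identities for it. The set $\E^{-1}$ is a coset. By (b),
$\E^{-1}\circ\E$ and $\E\circ\E^{-1}$ are contained in identities, and hence
equal to them. By symmetry all of this holds also for $\bullet$.

There remains the interchange law. Consider a $2\times2$ array of cosets with
matching edges. Its two composites are cosets, and both contain the composite
of every $2\times2$ array of elements with matching edges. There is such an
array with any prescribed left germ: factor that germ, and use (a) to fill in
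the four places, row by row from the top left. So the two composites agree.
\boom

\noindent{\sc Proof of Proposition \ref{prop:plots}.}
By \ref{lem:E} and \ref{lem:T}, the map $\gamma\mapsto\E_\gamma$ is
multiplicative. It therefore extends to a morphism $s\mapsto\E_s$ from $\Pi$
to the double groupoid of cosets. If $s$ is given by a word in
$q(\gamma_1),\dots,q(\gamma_j)$, then $\E_s$ is the same word in
$\E_{\gamma_1},\dots,\E_{\gamma_j}$. Consequently $\E_s$ consists exactly of
the pairs $(f,\sum g_i^*\omega)$, where $f$ is a germ of a plot through $s$
and the $g_i$ are the letters of any word representing $f$.

Now (i) is the equation $\E_{q(\gamma)}=\E_\gamma$, and (ii) is property (a)
for $\E_s$. For (iii), suppose that $(f,\theta)$ and $(f,\theta')$ both lie
in $\E_s$. By (b) we have $(f,\theta')=(f,\theta)\circ[g]$, where
$g(0)=\eps rs$. Cancelling $f$ gives $q\circ g=q\circ\eps rf$, and so
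$g=\eps rf$ by the injectivity assumption. Thus $[g]$ is an identity, and
$\theta'=\theta$.
\boom

\section{THE INTEGRABILITY CRITERION}

\begin{thm}\label{thm:LA}
An \LA-groupoid $(\Om;H,B;M)$ integrates to a double Lie groupoid if and only
if the Lie algebroid $\Om\to H$ is integrable and the monodromy of $\Om$ is
uniformly discrete.

In that case $\Pi(\Om)$ is a double Lie groupoid which integrates $\Om$, and
$q$ is a local diffeomorphism. Every morphism from $\Om$ to the \LA-groupoid
of a double Lie groupoid $S$ integrates to a unique morphism $\Pi(\Om)\to S$.
\end{thm}

We prove the necessity in a slightly stronger form, for use below.

\begin{lem}\label{lem:nec}
Let $\Om'$ be the \LA-groupoid of a double Lie groupoid $S$. Let
$\Om\to\Om'$ be a morphism of \LA-groupoids which is fibrewise bijective and
covers a local diffeomorphism of $H$ to the base of $\Om'$. Then $\Om\to H$
is integrable and the monodromy of $\Om$ is uniformly discrete.
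\end{lem}

\pf Integrability follows from (L3). By (L2) the morphism integrates to
$\chi\colon\Ga\to S$, which is a local diffeomorphism. The uniqueness in
(L2), applied to $\Ga$ and to $\Ga_2$, shows that $\chi$ is multiplicative,
so it factors through $q$. For $k\in N_y$ we therefore have
$\chi(\exp k)=\chi(\exp 0_y)$. Since $\chi\circ\Exp$ is injective near each
$0_m$, this forces $k=0$ when $k$ is near $0_m$.
\boom

\noindent{\sc Proof of Theorem \ref{thm:LA}.}
Suppose that $\Om\to H$ is integrable and $N$ is uniformly discrete.

We first show that $q$ is injective near $\eps v$. Let $m$ be the source of
$v$, and let $\gamma,\gamma'$ be near $\eps v$ with $q(\gamma)=q(\gamma')$.
They have the same edges, so $\gamma^{-1}\bullet\gamma'$ is defined. It lies
near $1_m$, and its image in $\Pi$ is an identity $1_h$. By \ref{lem:Exp} it
equals $\exp(k\cdot0_h)$, with $k\in Z$ near $0_m$. By (\ref{eq:exp}) we have
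$q(\exp k)\circ1_h=1_h$, so that $k\in N$. Hence $k=0$ and $\gamma=\gamma'$.

Next we construct charts. Let $s\in\Pi$. By \ref{prop:plots}(ii) there is a
plot $\sigma$, defined on a neighbourhood $U$ of $\ell s$ in $V$, with
$\ell\sigma(v)=v$ and $\sigma(\ell s)=s$. Let $W$ be an open neighbourhood of
$\eps rs$ on which $q$ is injective, and put
$$
X=\{(v,\gamma)\in U\times W\mid r\sigma(v)=\ell\gamma\},\qquad
\varphi(v,\gamma)=\sigma(v)\circ q(\gamma).
$$
Since $\ell$ is a submersion, $X$ is a manifold of the same dimension as
$\Ga$. The map $\varphi$ is a plot whose image contains $s$. It is injective,
because its left edge determines $v$, and cancellation then determines
$q(\gamma)$.

Let $f$ be any plot with $f(u)=\varphi(v,\gamma)$. Near $u$, the horizontal
product $\sigma(\ell f)^{-1}\circ f$ is a plot, with value $q(\gamma)$ at
$u$. By \ref{prop:plots}(i) it equals $q\circ g$, where $g$ is smooth and
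$g(u)=\gamma$. Thus $f=\varphi(\ell f,g)$ near $u$. This shows that
$f^{-1}(\varphi(X))$ is open and that $\varphi^{-1}\circ f$ is smooth on it.
Taking $f$ to be another map of the form $\varphi$, we see that these maps
form an atlas. For the resulting manifold structure, the smooth maps into
$\Pi$ are precisely the plots.

It follows that the edge maps, identities and inversions are smooth. By
\ref{prop:plots}(ii), each pair of adjacent edges has local sections through
every point, and so is a submersion. The two sets of composable pairs are
therefore manifolds, and both products are smooth because products of plots
are plots. So $\Pi$ is a double Lie groupoid.

The map $q$ is smooth. By \ref{prop:plots}(i) it has local sections through
every point, and as the dimensions agree it is a local diffeomorphism. Being
a morphism of groupoids over $H$, it identifies the Lie algebroid of
$\Pi\gpd H$ with $\Om$. Since $q$ is multiplicative, the horizontal structure
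maps of $\Pi$ differentiate to the structure maps of $\Om\gpd B$.

Finally, a morphism from $\Om$ to the \LA-groupoid of $S$ integrates to a
unique multiplicative map $\Ga\to S$, as in \ref{lem:nec}. The induced
morphism $\Pi\to S$ carries plots to smooth maps, and so is smooth.
\boom

To pass to double Lie algebroids we quote the first step of the integration.

\begin{thm}\label{thm:BCH} {\bf \cite[\S5]{BCH16}, \cite[3.14]{BCH22}}
Let $(\A;A,B;M)$ be a double Lie algebroid such that $\A\to B$ is integrable.
Then the source 1-connected groupoid $\Om\gpd B$ of $\A\to B$ is an
\LA-groupoid over $\G(A)$, with double Lie algebroid $\A$. Every morphism
from $\A$ to the double Lie algebroid of an \LA-groupoid $\Om'$ integrates to
a unique morphism $\Om\to\Om'$.
\end{thm}

\begin{thm}\label{thm:DLA}
A double Lie algebroid $(\A;A,B;M)$ is the double Lie algebroid of a double
Lie groupoid if and only if the following hold.
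\begin{itemize}
\item[{\em (1)}] The Lie algebroid $\A\to B$ is integrable.
\item[{\em (2)}] The Lie algebroid $\Om\to\G(A)$ of {\em \ref{thm:BCH}} is
integrable.
\item[{\em (3)}] The monodromy of $\Om$ is uniformly discrete.
\end{itemize}
In that case $\Pi(\Om)$ integrates $\A$, and it has a unique morphism to any
other integration which induces the identity of $\A$.
\end{thm}

\pf Let $S$ integrate $\A$, and let $\Om'$ be its \LA-groupoid. Then
$\Om'\gpd B$ integrates $\A\to B$, which gives (1). The morphism
$\Om\to\Om'$ of \ref{thm:BCH} covers a local diffeomorphism. It is the
identity on $B$ and on the core, so it is fibrewise bijective. Now
\ref{lem:nec} gives (2) and (3). The converse and the last statement follow
from \ref{thm:LA} and \ref{thm:BCH}.
\boom

By the universal property, integrating first in the other direction produces
the same double Lie groupoid.

Conditions (1) and (2) concern ordinary Lie algebroids, for which one has the
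theorem of Crainic and Fernandes \cite{CF}. Condition (3) is modelled on
theirs. Our use of a presentation is modelled on the associative completion
of a local Lie groupoid, whose smoothness was characterized by Fernandes and
Michiels \cite{FM}. The groupoids $\Ga$ and $\Ga_2$ were studied by Stefanini
\cite{St07,St09}, who gave lifting conditions under which $\Ga$ is itself a
double groupoid, and noted that they are far from necessary. Transitive
double Lie algebroids were treated by Jotz Lean and Mackenzie \cite{JM}.

We have no general integral formula for $N$ comparable with the curvature
formula of \cite{CF}. In \S\ref{sect:no} we obtain such a formula for certain
of its elements in a family of examples.

\section{THE DOUBLE OF A LIE BIALGEBROID}
\label{sect:bi}

A {\em symplectic double groupoid} is a double Lie groupoid $S$ with a
symplectic form which is multiplicative for both products. Its sides are then
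Poisson groupoids in duality, and its \LA-groupoid is the cotangent groupoid
$T^*H\gpd A^*$ \cite{M99}. By its Lie bialgebroid we mean that of $H$.

For any Poisson groupoid $H$, the cotangent groupoid $\Om=T^*H$ is an
\LA-groupoid, whose product is characterized by
\begin{equation}\label{eq:cot}
\langle\alpha\cdot\beta,X\cdot Y\rangle=
\langle\alpha,X\rangle+\langle\beta,Y\rangle
\end{equation}
for composable $X,Y\in TH$. Its double Lie algebroid is the cotangent double
$T^*A$ \cite{M00,M11}. Its core is $T^*M$, and up to sign $\partial_A$ and
$\partial_B$ are the transposes of the anchors $a_*$ and $a$. So $Z$ is the
annihilator of $a(A)+a_*(A^*)$.

Suppose that $H$ is integrable as a Poisson manifold. Then $\Ga$ carries a
multiplicative symplectic form $\omega$ with
\begin{equation}\label{eq:IM}
i_{\vec\alpha}\,\omega=\top^*\alpha
\end{equation}
for all 1-forms $\alpha$ on $H$ \cite{MX}; it can be obtained by applying
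(L2) to the canonical form on $T^*H$ \cite{BCO}. This form satisfies
(\ref{eq:omega}). Indeed $\mu^*\omega-p_1^*\omega-p_2^*\omega$ is closed and
multiplicative on $\Ga_2$. By (\ref{eq:cot}) and (\ref{eq:IM}) it pairs the
Lie algebroid $\Om_2$ to zero with the tangent bundle of the base. On a
source connected groupoid such a form vanishes \cite[\S3]{BCWZ}.

\begin{thm}\label{thm:Poisson}
For a Poisson groupoid $H$ the following are equivalent.

{\em (i)} $H$ is a side of a symplectic double groupoid.

{\em (ii)} The \LA-groupoid $T^*H$ integrates to a double Lie groupoid.

{\em (iii)} $H$ is integrable as a Poisson manifold, and the monodromy of
$T^*H$ is uniformly discrete.
\end{thm}

\pf We have recalled that (i) implies (ii), and (ii) is equivalent to (iii)
by \ref{thm:LA}. Assume (iii). Then $q$ is a local diffeomorphism, so
\ref{prop:plots}(iii) assigns a 2-form $\sum g_i^*\omega$ to every plot,
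compatibly with precomposition. Applied to the charts, this defines a 2-form
$\omega_\Pi$ on $\Pi$ whose pullback by any plot is $\sum g_i^*\omega$. From
this description, $\omega_\Pi$ is closed, it is multiplicative for both
products, and $q^*\omega_\Pi=\omega$.

Equation (\ref{eq:IM}) holds for $\omega_\Pi$ along the identities, and hence
everywhere by multiplicativity. Let $X$ lie in the kernel of $\omega_\Pi$.
Then (\ref{eq:IM}) gives $\top_*X=0$. The vertical inversion reverses the
sign of $\omega_\Pi$, so also $\bot_*X=0$. Thus $X$ is a value of some
$\vec\alpha$, and (\ref{eq:IM}) now gives $X=0$. So $\omega_\Pi$ is
symplectic, and by (\ref{eq:IM}) it induces the given Poisson structure on
$H$.
\boom

We can now state the global form of Mackenzie's theorem.

\begin{thm}\label{thm:Manin}
Let a vector bundle $A$ and its dual $A^*$ both be Lie algebroids, with no
compatibility assumed. The following are equivalent.

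{\em (i)} $(A,A^*)$ is the Lie bialgebroid of a symplectic double groupoid.

{\em (ii)} $T^*A$, with the four Lie algebroid structures of
{\em \cite[\S3]{M98}}, is the double Lie algebroid of a double Lie groupoid.

{\em (iii)} $(A,A^*)$ is a Lie bialgebroid, $A$ is integrable, the Poisson
groupoid $H=\G(A)$ is integrable as a Poisson manifold, and the monodromy of
$T^*H$ is uniformly discrete in $T^*M$.
\end{thm}

\pf That (i) implies (ii) was recalled above. Assume (ii). Then $A$ is
integrable, and by \cite[\S\S2--3]{M98} the pair $(A,A^*)$ is a Lie
bialgebroid. So $H=\G(A)$ is a Poisson groupoid \cite{MX}. The source fibres
of $T^*H\gpd A^*$ are affine bundles over those of $H$, so $T^*H$ is the
\LA-groupoid which \ref{thm:BCH} associates with $T^*A$. Thus \ref{thm:DLA}
gives (iii). Finally (iii) implies (i) by \ref{thm:Poisson}.
\boom

Infinitesimally, Mackenzie's theorem has been given a shorter formulation by
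Voronov \cite{V}, and a fuller account is in \cite{M11}. Globally, the
implication (i)$\,\Rightarrow\,$(ii) is Mackenzie's. Its converse says that
the existence of a symplectic structure is never a further obstruction.

\section{MATCHED PAIRS AND TRANSITIVE DOUBLES}

The monodromy lies in $Z$, so it is trivial when $Z=0$. In that case the
first two conditions of \ref{thm:DLA} also simplify.

\begin{thm}\label{thm:Z0}
Let $(\A;A,B;M)$ be a double Lie algebroid for which
$(\partial_A,\partial_B)\colon C\to A\oplus B$ is injective. Then $\A$
integrates to a double Lie groupoid if and only if $A$ and $B$ are
integrable.
\end{thm}

\pf The necessity is clear. Suppose that $A$ and $B$ are integrable, and put
$H=\G(A)$. The two anchors of $\A$ define a morphism of Lie algebroids from
$\A\to B$ to the product of $TA\to TM$ and $TB\to B$; for the first factor
this is Condition II of \cite{M98}. The factors integrate to $TH$ and to
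$B\times B$. An element of the kernel projects to zero in $A$. It is
therefore the translate of a core element $c$, and its two anchors vanish
only if $\partial_Ac=0$ and $\partial_Bc=0$. So the morphism is fibrewise
injective, and (L3) gives condition (1).

Next consider $(\tilde\ell,\tilde a,\tilde r)\colon\Om\to B\times TH\times B$.
As in \ref{lem:Exp}, its kernel consists of the elements $k\cdot0_h$ with
$k\in Z$. So (L3) gives (2). Condition (3) holds because $Z=0$.
\boom

\begin{cor}\label{cor:mp}
{\em (i)} The vacant double Lie algebroid of a matched pair $A$, $B$
integrates to a double Lie groupoid if and only if $A$ and $B$ are
integrable.

{\em (ii)} A Lie bialgebroid with $a(A)+a_*(A^*)=TM$ comes from a symplectic
double groupoid if and only if $A$ and $A^*$ are integrable.
\end{cor}

\pf In (i) the core is zero \cite[\S4]{M98}. In (ii) we have $Z=0$, and
\ref{thm:Manin} applies.
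\boom

Part (i) assumes neither completeness of the two actions nor integrability of
the Lie algebroid $A\oplus B$. The double source map of the resulting double
groupoid is a local diffeomorphism, though not necessarily a bijection. Over
a point, compare \cite{LW} and \cite[\S4.2]{An}.

When $M$ is a point, part (ii) is the theorem of Lu and Weinstein \cite{LW}.
In general its hypothesis says that the Courant algebroid $A\oplus A^*$ is
transitive. \'Alvarez \cite{Al24} constructed a symplectic double groupoid in
this case, assuming that the Atiyah algebroid of the Courant algebroid is
integrable. The corollary removes that assumption.

For condition (3) it is enough that $Z$ vanish generically. This parallels
Debord's theorem \cite{D} on Lie algebroids with generically injective
anchor.

\begin{prop}
Let $\Om$ be an \LA-groupoid such that $\Om\to H$ is integrable and $Z_m=0$
for a dense set of $m\in M$. Then $\Om$ integrates to a double Lie groupoid.

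In particular, a Poisson groupoid which is integrable as a Poisson manifold,
and for which $a(A)+a_*(A^*)=TM$ on a dense set, is a side of a symplectic
double groupoid.
\end{prop}

\pf Let $k\in N_y$ lie in the domain of one of the maps $\Exp$ of
\ref{lem:Exp}. The map $y'\mapsto1_{y'}$ is a plot, with value $q(\Exp k)$ at
$y$. By \ref{prop:plots}(i) we can write $1_{y'}=q(\Exp w(y'))$ near $y$,
where $w$ is smooth and $w(y)=k$. By \ref{lem:Exp}, $w(y')\in Z_{y'}$. Thus
$w$ is a local section of $C$ which vanishes on a dense set, and $k=0$. So
$N$ is uniformly discrete, and \ref{thm:LA} and \ref{thm:Poisson} apply.
\boom

\section{POISSON GROUPOIDS WITH NO DOUBLE}
\label{sect:no}

Let $G$ be the group $\C^2$ with product
$$
(p,x)(p',x')=(p+p',\,x+e^px').
$$
The holomorphic bracket $\{p,x\}=x$ is multiplicative, since
$\{p+p',x+e^px'\}=x+e^px'$. We regard $G$ as a real Poisson Lie group by the
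rule $\{\Re u,\Re u'\}=\Re\{u,u'\}$ for holomorphic $u,u'$, and we identify
holomorphic covectors with their real parts.

Let $f_1,\dots,f_n$ be positive smooth functions on $M=\R$, and let $t$ be
the coordinate on $M$. Give the bundle of groups $H=\R\times G^n$ the Poisson
structure for which $t$ is a Casimir and the bracket on the $j$th factor is
$$
\{p_j,x_j\}=x_j/f_j(t).
$$
Each fibre is a Poisson Lie group, so $H$ is a Poisson groupoid over $\R$.
Both anchors of its Lie bialgebroid are zero, and $Z=T^*\R$.

In the coordinates $(t,f_j(t)p_j,x_j)$ the Poisson structure is linear. So
$H$ is integrable as a Poisson manifold, and $\Ga$ is the Hausdorff groupoid
$T^*\R\times(T^*G)^n$.

On the $j$th factor, the fibre of $B=A^*$ has the complex basis
$e_1=f_j\,dp_j$, $e_2=dx_j$, with $[e_1,e_2]=e_2$. The corresponding fibre of
$A$ has $[\partial_p,\partial_x]=\pm\partial_x$, the sign depending on
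conventions. The map $\partial_p\mapsto\pm e_1$, $\partial_x\mapsto e_2$ is
an isomorphism of Lie algebras and is equal to its own transpose. Hence the
dual Poisson groupoid $V$ is isomorphic to $H$, up to the sign of the Poisson
structure, and it too is integrable as a Poisson manifold.

\begin{prop}\label{prop:period}
For each $j$ and $t$, the covector $4\pi^2f_j'(t)\,dt$ belongs to the
monodromy group $N_t$ of $T^*H$.
\end{prop}

\pf We work in the $j$th factor, keep the other factors at the identity, and
omit the index. Where $x\neq0$, consider the 1-form
$$
\alpha=f(t)\Re\bigl(2\pi i\,dx/x\bigr)=-2\pi f(t)\,d\arg x .
$$
Its anchor has the flow $p\mapsto p-2\pi i\sigma$, with $t$ and $x$ fixed.
For $\phi\in\R$ let $h_\phi=(t,0,e^{i\phi})\in H$. Let $\gamma(t,\phi)\in\Ga$
be the image of $1_{h_\phi}$ under the time $1$ flow of $\vec\alpha$. Then
$\gamma$ has period $2\pi$ in $\phi$, and $\bot\gamma=h_\phi$.

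We first find the vertical edges of $\gamma$. By (\ref{eq:cot}), $\tilde r$
and $\tilde\ell$ restrict a covector to the fibre of $H$ and then translate
it to the identity, on the left and on the right respectively. The left
invariant coframe is $(dp,\,e^{-p}dx)$, and the right invariant coframe is
$(dp,\,dx-x\,dp)$. Therefore
$$
\tilde r\alpha=2\pi i\,fx^{-1}e^p\,e_2,\qquad
\tilde\ell\alpha=2\pi i\,(e_1+fx^{-1}e_2).
$$
Along the flow, $\tilde r\alpha$ stays in the abelian subalgebra $\C e_2$,
and its integral vanishes because $\int_0^1e^{-2\pi i\sigma}d\sigma=0$. So
$r\gamma$ is the identity. On the other hand $\tilde\ell\alpha$ is constant
along the flow, so $\ell\gamma=\exp2\pi i(e_1+fx^{-1}e_2)$. This element is
conjugate to $\exp2\pi ie_1$, which is central because its adjoint action is
trivial. Hence $\ell\gamma=\exp2\pi ie_1$ is independent of $\phi$.

By (\ref{eq:IM}) we have $L_{\vec\alpha}\,\omega=\top^*d\alpha$. The form
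$d\alpha$ is invariant under the flow, and $\omega$ pulls back to zero on the
identities. Hence
\begin{equation}\label{eq:area}
\gamma^*\omega=2\pi f'(t)\,d\phi\wedge dt .
\end{equation}

For $h\in H$ and $\kappa\in\R$ put $c(h,\kappa)=\exp(\kappa\,dt|_h)$. This is
the flow of the right invariant field of $dt$, starting from $1_h$, so
(\ref{eq:IM}) gives $c^*\omega=d\kappa\wedge dt$. By (\ref{eq:cot}) and
(\ref{eq:exp}),
\begin{equation}\label{eq:c}
q(c(h,\kappa))\circ q(c(h',\kappa'))=q(c(hh',\kappa+\kappa')).
\end{equation}
The core has rank one. So by \ref{lem:Ga}(i), the elements of $\Ga$ whose
right edge is an identity form a submanifold of dimension $\dim H+1$. The map
$c$ is an immersion into this submanifold, and therefore parametrizes it near
each double identity.

Now fix $(t_0,\phi_0)$. The squares $\gamma(t,\phi_0)$ and $\gamma(t,\phi)$
have the same left edge. By \ref{lem:Ga}(ii) and (iii) there is a smooth map
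$\xi(t,\phi)$ to $\Ga_2$, defined near $(t_0,\phi_0)$, with
$$
p_1\xi=\gamma(t,\phi_0),\qquad \mu\xi=\gamma(t,\phi),\qquad
p_2\xi(t_0,\phi_0)=1_{t_0}.
$$
The right edge of $p_2\xi$ equals that of $\gamma(t,\phi)$, which is an
identity. Hence $p_2\xi=c(h_{\phi_0}^{-1}h_\phi,\kappa)$ for a smooth
function $\kappa(t,\phi)$ which vanishes at $(t_0,\phi_0)$.

Pull back (\ref{eq:omega}) by $\xi$. The term from $p_1\xi$ is zero, since
that map depends on $t$ alone. With (\ref{eq:area}) we obtain
$2\pi f'\,d\phi\wedge dt=d\kappa\wedge dt$. So at $t=t_0$ we have
$\kappa=2\pi f'(t_0)(\phi-\phi_0)$, and the defining relations of $\Pi$ give
\begin{equation}\label{eq:rel}
q(\gamma(t_0,\phi))=q(\gamma(t_0,\phi_0))\circ
q\bigl(c(h_{\phi_0}^{-1}h_\phi,\ 2\pi f'(t_0)(\phi-\phi_0))\bigr)
\end{equation}
for $\phi$ near $\phi_0$. By (\ref{eq:c}) and (\ref{eq:rel}), the map
$$
\phi\longmapsto q(\gamma(t_0,\phi))\circ
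q\bigl(c(h_\phi^{-1},\,-2\pi f'(t_0)\phi)\bigr)
$$
from $\R$ to $\Pi$ is locally constant, and hence constant. Compare its
values at $0$ and $2\pi$, cancel $q(\gamma(t_0,0))$, and use (\ref{eq:c})
once more. The result is $q(\exp(4\pi^2f'(t_0)\,dt))=1_{t_0}$.
\boom

\begin{thm}\label{thm:no}
{\em (i)} There is a source 1-connected Hausdorff Poisson groupoid of
dimension five such that it and its dual are both integrable as Poisson
manifolds, but its Lie bialgebroid does not come from any symplectic double
groupoid. Its cotangent double does not come from any double Lie groupoid.

{\em (ii)} There is an \LA-groupoid over a simply connected Lie group which
is integrable as a Lie algebroid, but does not integrate to a double Lie
groupoid. Its double Lie algebroid has a point as base and a one-dimensional
core, and does not come from any double Lie groupoid.
\end{thm}

\pf For (i), take $n=1$ and $f(t)=1+t^2$. By \ref{prop:period}, $N_t$
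contains $8\pi^2t\,dt$. These covectors are nonzero for $t\neq0$ and tend to
zero with $t$. So $N$ is not uniformly discrete, and \ref{thm:Manin} applies.

For (ii), take $n=2$, $f_1(t)=e^t$ and $f_2(t)=e^{\sqrt2\,t}$. Since $t$ is a
Casimir, $T^*H$ restricts over $t=0$ to an \LA-groupoid $\Om_0$ over the
group $G\times G$, with core $\R\,dt$. The groupoids $\Ga$, $\Ga_2$ and $V$
for $\Om_0$ are the parts over $t=0$ of those for $T^*H$. In particular
$\Om_0$ is integrable as a Lie algebroid. The relations (\ref{eq:c}) and
(\ref{eq:rel}) at $t_0=0$ involve only these parts, so they hold in
$\Pi(\Om_0)$. The monodromy group of $\Om_0$ therefore contains
$4\pi^2({\mathbb Z}+\sqrt2\,{\mathbb Z})\,dt$, and is not discrete. Since
$G\times G$ is simply connected, both \ref{thm:LA} and \ref{thm:DLA} apply.
\boom

Part (i) gives a negative answer to both questions posed in
\cite[\S1]{St07}: an integrable Poisson groupoid need not have a symplectic
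double groupoid, and weak duality does not imply strong duality. Each fibre
of the example has a symplectic double groupoid, by \cite{LW}, and it is only
the family which does not. Part (ii) settles the integration problem for the
\LA-groups of \cite{An} in the negative, and shows that Lie's third theorem
fails for double Lie algebroids over a point. Both parts remain true under
any stricter definition of double Lie groupoid, such as that of \cite{M92}.

The two devices by which discreteness is destroyed are familiar. A period
with a critical point underlies the standard non-integrable Poisson manifolds
\cite{W87}, and incommensurable periods underlie the non-integrable Lie
2-algebra of Henriques \cite{He}. In the present examples the period is not
detected by the Poisson structure of either side groupoid. It arises only
when the two products are required to exist together.

\end{document}
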